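\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}

\begin{document}
\title{Absence of collapse and scattering at the critical mass for the stochastic nonlinear Schr\"odinger equation with Stratonovich noise}
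\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Schr\"odinger equation on $\R^2$ with a multiplicative noise that conserves mass. Without noise, the focusing equation has solitons and collapsing solutions at the mass of the ground state. We prove that a nondegenerate noise of arbitrarily small intensity prevents collapse, with probability one, for all $H^1$ data up to and including this mass. For homogeneous and isotropic noise, the solutions also scatter almost surely to the linear stochastic flow. At the critical mass, scattering is shown for data of finite variance.
\end{abstract}

\section{Introduction}

Let $W$ be a real-valued Wiener process which is smooth in space, and let $\lambda\in\{-1,1\}$. We consider
\begin{equation}\label{nls}
i\,d\psi+(\Delta\psi+\lambda|\psi|^2\psi)\,dt=\psi\circ dW(t)\quad\text{in }\R^2\times(0,\infty),\qquad \psi(0)=\psi_0\in H^1(\R^2).
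\end{equation}
For $\lambda=1$, Rasmussen, Gaididei, Bang and Christiansen \cite{RGBC} used this model to ask whether noise can stop critical collapse. The question was investigated numerically in \cite{DDM}, and it is the motivation which Chen, Hong and Prohl \cite{CHP} give for their analysis of a $\theta$-scheme. The mass $M=\|\psi(t)\|_{L^2}^2$ is constant along almost every path, so the noise cannot act through damping. The Hamiltonian $\mathcal H(\psi)=\frac12\|\nabla\psi\|_{L^2}^2-\frac\lambda4\|\psi\|_{L^4}^4$ is not conserved and has a positive drift.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$, and put $M_Q=\|Q\|_{L^2}^2$. For $W=0$, $\lambda=1$ and $M<M_Q$, solutions are global \cite{W83} and scatter \cite{Dod}. At $M=M_Q$ both properties fail, as is seen from the soliton $e^{it}Q$ and the collapsing solution
\begin{equation}\label{pc}
\frac1{T-t}\,Q\Big(\frac x{T-t}\Big)\exp\Big(\frac i{T-t}-\frac{i|x|^2}{4(T-t)}\Big).
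\end{equation}
Up to symmetries, \eqref{pc} is the only collapsing solution of this mass \cite{Mer}.

The known results for conservative noise indicate that collapse persists. In the supercritical case a nondegenerate noise produces it with positive probability \cite{DBD05}. Collapsing solutions of \eqref{nls} with mass slightly above $M_Q$ are constructed in \cite{FSZ}. Su and Zhang \cite{SZ} prove global existence for $M<M_Q$ and construct collapsing solutions with $M=M_Q$. Their construction is pathwise: the initial datum depends on the noise, whose coefficients are flat at the point of collapse. In the opposite direction, \cite{BRZ} shows that a large \emph{non-conservative} noise prevents blow-up with high probability.

Less is known about large times. Scattering holds for noise of finite total quadratic variation \cite{HRZ}, for noise that decays in time \cite{FZ}, and for small noise that is localized in space \cite{FXZ}. These results concern dimensions $d\ge3$, and the noise fades along the solution. A homogeneous noise does not fade. It makes the mean variance grow like $t^3$; see \cite{HKOS} for the linear and \cite{Fan} for the nonlinear equation.

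Our first aim is to show that conservative noise does prevent collapse at the critical mass. Let $T^*$ be the maximal existence time. Suppose that at each point the Hessian of some coefficient of the noise is not a multiple of the identity. Then, for $\lambda=1$ and any intensity of the noise,
\begin{equation}\label{r1}
\PP[T^*=\infty]=1\qquad\text{for all }\psi_0\in H^1\text{ with }M\le M_Q;
\end{equation}
see Theorem \ref{thm1}. The proof uses the quadratic invariant $\cD$ of the pseudo-conformal symmetry, which is nonnegative at the critical mass by an observation of Banica \cite{Ban}. Collapse forces $\cD$ to vanish at $T^*$. Under noise, $\cD$ is a submartingale of squared Bessel type, and the amount of noise that it receives before $T^*$ can be predicted up to a constant factor. Such a process cannot end at zero.

We then determine the behavior as $t\to\infty$ for homogeneous, isotropic noise. Let $U(t,s)$ be the flow of \eqref{nls} without the cubic term. Theorem \ref{thm2} states that, almost surely,
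\begin{equation}\label{r2}
\lim_{n\to\infty}\sup_{t\ge n}\|\psi(t)-U(t,n)\psi(n)\|_{L^2}=0,\qquad\int_0^\infty\la t\ra^\beta\|\psi(t)\|_{L^4}^4\,dt<\infty\quad(\beta<2).
\end{equation}
This holds for $\lambda=-1$ and every mass, for $\lambda=1$ and $M<M_Q$, and for $\lambda=1$, $M=M_Q$ and $|x|\psi_0\in L^2$. Thus an arbitrarily weak noise removes both obstructions at the critical mass. The main difficulty at $M=M_Q$ is a bubble that concentrates in infinite time. On such a bubble both the effect of the noise and the coercivity of the energy degenerate.

We build on several known tools: the interaction Morawetz identity \cite{CKSTT,PV}, its use with slowly varying weights for focusing equations \cite{Dod,DM}, a localization inequality from \cite{OT}, and the fourth moment equation for waves in random media, see \cite{GS}. No claim is made for $\lambda=1$ and $M>M_Q$.

Section \ref{s2} collects the local theory and the basic identities. Section \ref{s3} proves \eqref{r1}. Section \ref{s4} establishes decay for the linear flow and a criterion for scattering. Section \ref{s5} contains the nonlinear estimates at the critical mass, and Section \ref{s6} combines them to prove \eqref{r2}.

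\section{Preliminaries}\label{s2}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $S(t)=e^{it\Delta}$ and $\la x\ra=(1+|x|^2)^{1/2}$. The constants $c,C$, and those implicit in $\ls$ and $\asymp$, may depend on the noise, the mass and parameters that have been fixed, but not on time. The datum $\psi_0\ne0$ is deterministic.

Let $W=\sum_\ell e_\ell\beta_\ell$, with real $e_\ell\in C^2(\R^2)$ and independent $(\cF_t)$-Brownian motions $\beta_\ell$. We use three conditions.
\begin{itemize}
\item[(N1)] $\sup_x\sum_\ell\big(|e_\ell|^2+|\nabla e_\ell|^2+|\nabla^2e_\ell|^2\big)(x)<\infty$.
\item[(N2)] For every $x$ there is $\ell$ such that $\nabla^2e_\ell(x)$ is not a multiple of the identity.
\item[(N3)] $(e_\ell)$ is an orthonormal basis of the real Hilbert space $\mathcal K$ with reproducing kernel $R(x-y)$, where $R(x)=\int e^{ik\cdot x}\hat R(k)\,dk$ and $\hat R\ge0$ is a nonzero radial Schwartz function.
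\end{itemize}
Condition (N1) is always assumed. Conditions (N1) and (N2) allow trace-class and finite-dimensional noises, for example $e_1=\cos x_1$, $e_2=\sin x_1$. Condition (N3) describes the noise with covariance $(t\wedge s)R(x-y)$, and it implies the other two. None of them restricts the intensity.

\begin{definition}
A mild solution on a random interval $[0,T^*)$ is an adapted process with paths in $C([0,T^*);H^1)\cap L^4_{\rm loc}([0,T^*);W^{1,4})$ such that
\[
\psi(t)=S(t)\psi_0+\int_0^tS(t-s)\Big(i\lambda|\psi|^2-\tfrac12\sum_\ell e_\ell^2\Big)\psi\,ds-i\int_0^tS(t-s)\psi\,dW(s).
\]
\end{definition}

Let $Y=C(I;L^2)\cap L^4(I\times\R^2)$ for a time interval $I$. By the Strichartz estimates, the $Y$-norm of $S(\cdot)g$ is $\ls\|g\|_2$. The $Y$-norm of a Duhamel integral is controlled by the $L^{4/3}_{t,x}$- or $L^1_tL^2_x$-norm of the forcing. The stochastic version \cite{BM,Hor} is
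\[
\EE\Big\|\sum_\ell\int_0^tS(t-s)g_\ell(s)\,d\beta_\ell\Big\|_Y^2\ls\EE\int_I\sum_\ell\|g_\ell\|_2^2\,ds .
\]
By (N1), $\sum_\ell\|ue_\ell\|_{H^k}^2\ls\|u\|_{H^k}^2$ for $k=0,1$. The truncated fixed point argument of \cite{DBD03,Hor} therefore gives a unique maximal mild solution. It has constant mass and the Markov property. Moreover,
\begin{equation}\label{crit}
\int_0^{T^*}\|\psi\|_4^4\,dt=\infty\qquad\text{a.s. on }\{T^*<\infty\}.
\end{equation}
This follows from $\|\nabla(|\psi|^2\psi)\|_{L^{4/3}_{t,x}}\ls\|\psi\|_{L^4_{t,x}}^2\|\nabla\psi\|_{L^4_{t,x}}$, applied between stopping times on which the $L^4_{t,x}$-norm is small.

For $\cF_s$-measurable $g\in L^2$, let $U(t,s)g$ solve the equation without the cubic term, starting from $g$ at time $s$. It also has constant mass. It\^o's formula for the inner product of $\psi$ and $u=U(\cdot,0)\psi_0$ gives
\begin{equation}\label{ws}
\|\psi(t)-u(t)\|_2^2\le2\int_0^t\|\psi\|_4^3\|u\|_4\,ds .
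\end{equation}

Put $f=|\psi|$, $j=\Im(\bar\psi\nabla\psi)$ and $v=j/f^2$ on $\{f>0\}$, so that $|\nabla\psi|^2=|\nabla f|^2+f^2|v|^2$. We work with pairs of points $(x,y)$ and set
\[
d\nu=f(x)^2f(y)^2\,dx\,dy,\quad z=x-y,\quad w=v(x)-v(y),\quad\xi_\ell=\nabla e_\ell(x)-\nabla e_\ell(y).
\]
The inner product and norm of $L^2(\nu)$ are $\la\cdot,\cdot\ra_\nu$ and $\|\cdot\|_\nu$. Fix a smooth radial $b(z)\asymp\min(1,|z|^2)$ which equals $|z|^2$ near $0$ and is constant for $|z|\ge1$. Define
\begin{gather*}
\cE(f)=\|\nabla f\|_2^2-\tfrac\lambda2\|f\|_4^4,\qquad E=\|w\|_\nu^2+2M\cE(f)=4M\mathcal H(\psi)-2\Big|\int j\,dx\Big|^2,\\
V=\|z\|_\nu^2,\qquad G=\la z,w\ra_\nu,\qquad m=m(f)=\int b(z)\,d\nu>0,\qquad\mu=\sum_\ell\|\xi_\ell\|_\nu^2 .
\end{gather*}
Then $\mu\ls m\ls\min(1,V)$. Under (N3), $\mu=2\iint|k|^2(1-\cos k\cdot z)\hat R\,dk\,d\nu\asymp m$. For an even weight $a$, let $G_a=\la\nabla a(z),w\ra_\nu$ and
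\[
N_a(f)=\iint\Big(2\nabla^2a(z)[\nabla f(x),\nabla f(x)]-\tfrac\lambda2\Delta a(z)f(x)^4-\tfrac12\Delta^2a(z)f(x)^2\Big)f(y)^2\,dx\,dy .
\]

\begin{lemma}\label{ident}
Let $a$ be even, with bounded derivatives of orders one to four. On $[0,T^*)$ we have $\frac d{dt}\int a\,d\nu=2G_a$ whenever the integral is finite, and
\begin{align}
dG_a&=\sd_a\,dt-\sum_\ell\la\nabla a,\xi_\ell\ra_\nu\,d\beta_\ell,\qquad\sd_a:=2\int\nabla^2a(z)[w,w]\,d\nu+2N_a(f),\label{dG}\\
dE&=\mu\,dt-2\sum_\ell\la w,\xi_\ell\ra_\nu\,d\beta_\ell .\label{dE}
\end{align}
If $V(0)<\infty$, then $V$ stays finite, $V'=4G$ and $dG=2E\,dt-\sum_\ell\la z,\xi_\ell\ra_\nu\,d\beta_\ell$.
\end{lemma}

\begin{proof}
After regularization as in \cite{DBD03,DBD05}, It\^o's formula gives the local laws
\[
\partial_tf^2=-2\operatorname{div}j,\qquad dj=\Big(-2\operatorname{div}\Re(\nabla\psi\otimes\nabla\bar\psi)+\tfrac12\nabla\Delta f^2+\tfrac\lambda2\nabla f^4\Big)dt-f^2\nabla dW .
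\]
Insert them in $G_a=2\iint\nabla a(z)\cdot j(x)f(y)^2$. Use $\Re(\nabla\psi\otimes\nabla\bar\psi)=\nabla f\otimes\nabla f+f^2v\otimes v$ and symmetrize in $x,y$ to get \eqref{dG}. The deterministic flow conserves $E$, while the noise fixes $f$ and shifts $v$ by $-\nabla W$. This gives \eqref{dE}. For bounded $1$-Lipschitz $\phi\ge0$, the first law yields
\begin{equation}\label{speed}
\Big|\frac d{dt}\|\phi(z)\|_\nu\Big|\le2\|w\|_\nu .
\end{equation}
Hence $V$ stays finite, and the last formulas follow by approximating $a=|z|^2/2$.
\end{proof}

We close with facts on the ground state, for $\lambda=1$. Let $\cQ$ be the set of all translates of the functions $sQ(s\,\cdot)$, $s>0$, and put
\[
\Gamma(g)=\inf_{q\in\cQ}\big(\|g-q\|_4^4+\|q\|_4^4\|g-q\|_2^2\big)\le\|g\|_4^4 .
\]
The sharp Gagliardo--Nirenberg inequality \cite{W83} and its stability read
\begin{equation}\label{GN}
\|g\|_4^4\le\frac2{M_Q}\|g\|_2^2\|\nabla g\|_2^2,\qquad\Gamma(g)\ls\cE(g)\quad\text{if }g\ge0,\ \|g\|_2^2\le M_Q .
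\end{equation}
To obtain the second bound, scale so that $\|\nabla g\|_2=1$. It is trivial unless $\cE(g)$ is small. In that case the quantitative stability of the inequality \cite{W85,CFL} gives $q\in\cQ$ with $\|q\|_4\asymp1$ and $\|g-q\|_{H^1}^2\ls\cE(g)$.

\begin{lemma}
There is $m_0>0$ such that, for all $f\ge0$ of mass $M_Q$,
\begin{equation}\label{mf}
m\|f\|_4^4\ls1+\Gamma(f),\qquad\text{and}\qquad m\|f\|_4^4\gtrsim1\quad\text{if }m\le m_0 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from $|m(f)^{1/2}-m(q)^{1/2}|\ls\|f-q\|_2$ and $m(q)\|q\|_4^4\ls1$ for $q\in\cQ$. For the second, take $r^2=Cm\le1$ with $C$ large. The inequalities of Chebyshev and Young give $M_Q^2/2\le\nu(|z|\le r)\le\pi r^2\|f\|_4^4$.
\end{proof}

If $\lambda=-1$ or $M\le M_Q$, then $\cE(f)\ge0$ and $\|w\|_\nu^2\le E$. Thus $E$ is a nonnegative local submartingale with bounded drift, and it has a finite limit at $T^*$ on $\{T^*<\infty\}$. If $\lambda=-1$ or $M<M_Q$, then also $\|f\|_4^4\ls E$, and \eqref{crit} gives $T^*=\infty$.

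\section{Absence of collapse at the critical mass}\label{s3}

In this section $\lambda=1$, $M=M_Q$, and (N1), (N2) hold. Suppose for the moment that $V(0)<\infty$. Let $\Pi$ be the projection in $L^2(\nu;\R^2)$ onto the orthogonal complement of $z$. Define
\[
\cD=EV-G^2=V\big(\|\Pi w\|_\nu^2+2M\cE(f)\big)\ge0,\qquad\Lambda(t)=\int_0^tV\sum_\ell\|\Pi\xi_\ell\|_\nu^2\,ds .
\]
In It\^o's formula for $\cD$ the two terms $4EG\,dt$ cancel. Lemma \ref{ident} thus gives
\begin{equation}\label{dD}
d\cD=d\Lambda-2V\sum_\ell\la\Pi w,\Pi\xi_\ell\ra_\nu\,d\beta_\ell,\qquad d\la\cD\ra\le4\cD\,d\Lambda,\qquad\Lambda'\ls V^2 .
\end{equation}

\begin{lemma}\label{rate}
If $\PP[T^*<\infty]>0$, then $V(0)<\infty$. Almost surely on $\{T^*<\infty\}$ we have $\cD(t)\to0$ as $t\uparrow T^*$, and
\begin{equation}\label{clock}
0<\liminf_{t\uparrow T^*}\frac{\Lambda(T^*)-\Lambda(t)}{V(t)^{5/2}}\le\limsup_{t\uparrow T^*}\frac{\Lambda(T^*)-\Lambda(t)}{V(t)^{5/2}}<\infty .
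\end{equation}
\end{lemma}

\begin{proof}
We work on $\{T^*<\infty\}$ and write $T=T^*$. Constants may be random.

\emph{Step 1: The variance.} The process $E$ converges to some $E_*<\infty$. By \eqref{crit}, \eqref{GN} and \eqref{mf}, $m(t_n)\to0$ along a sequence $t_n\uparrow T$. Apply \eqref{speed} on $[t,t_n]$ with $\phi=\min(|z|,r)$, and let $n\to\infty$ and then $r\to\infty$. As in \cite{Ban}, we obtain
\[
V(t)^{1/2}\le2\int_t^TE^{1/2}ds\ls T-t .
\]
In particular $V(0)<\infty$. Since $G^2$ and $\cD$ are at most $EV$, both are $O((T-t)^2)$.

The drift of $E+V$ is $O(E+V)$ and its quadratic variation has density $O((E+V)^2)$, with deterministic constants. Hence $\log(E+V)$ stays bounded on $[0,T)$, and so $E_*>0$.

A continuous local martingale $N$ with finite quadratic variation is a time-changed Brownian motion, so $|N_T-N_t|\ls(\la N\ra_T-\la N\ra_t)^{3/7}$. For the martingale part of $G$, the remaining quadratic variation is $O((T-t)^5)$. Therefore $G(t)\sim-2E_*(T-t)$. For the martingale part of $\cD$ it is $O((T-t)^7)$, by \eqref{dD}. Since $\cD(T)=0$ and $\Lambda$ increases, we get
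\begin{equation}\label{asym}
V(t)\sim4E_*(T-t)^2,\qquad\cD(t)\ls(T-t)^3 .
\end{equation}
The momentum $\int j\,dx$ is a local martingale with bounded diffusion coefficient. So the center of mass $x(t)$ converges to a point $x_*$.

\emph{Step 2: The profile.} Let $\tilde z=z/V^{1/2}$. From $V'=4G$ and the continuity equation,
\[
\frac d{dt}\int\phi(\tilde z)\,d\nu=2V^{-1/2}\la\nabla\phi(\tilde z),\Pi w\ra_\nu .
\]
Taking $\phi=(|\cdot|-r)_+^2$ gives, uniformly in $r$,
\[
\Big|\frac d{dt}\big\|(|\tilde z|-r)_+\big\|_\nu\Big|\le\frac{2\cD^{1/2}}V\ls(T-t)^{-1/2}.
\]
The right side is integrable. Hence $|\tilde z|^2$ is uniformly integrable with respect to $\nu(t)$, $t<T$.

Put $g_t=V^{1/2}f(t,x(t)+V^{1/2}\,\cdot)$. These functions are centered and have a fixed variance, so $\|g_t\|_4\gtrsim1$. Also $\cE(g_t)\le\cD/(2M)\to0$. By \eqref{GN} there are $q_t\in\cQ$ with $\|q_t\|_4\gtrsim1$ and $\|g_t-q_t\|_2\to0$. Their centers are bounded. Their widths cannot tend to zero along any sequence, because $\|\tilde z\|_\nu=1$ and $|\tilde z|^2$ is uniformly integrable. Thus every sequence $t_n\uparrow T$ has a subsequence along which $g_t$ converges in $L^2$ to some $q\in\cQ$.

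\emph{Step 3: The clock $\Lambda$.} By (N2), choose $\ell$ such that $H=\nabla^2e_\ell(x_*)$ is not a multiple of the identity. We have
\[
V^{-1}\|\Pi\xi_\ell\|_\nu^2=\min_{\alpha\in\R}\|V^{-1/2}\xi_\ell-\alpha\tilde z\|_\nu^2 ,
\]
and the minimizer is bounded. In the rescaled variables, $V^{-1/2}\xi_\ell\to H\tilde z$ locally uniformly. Along a subsequence as in Step 2, Fatou's lemma bounds the lower limit from below by
\[
\min_\alpha\iint|(H-\alpha)(x-y)|^2q(x)^2q(y)^2\,dx\,dy>0 .
\]
Hence $\Lambda'\asymp V^2$ near $T$, and \eqref{clock} follows from \eqref{asym}.
\end{proof}

\begin{theorem}\label{thm1}
Assume {\rm(N1)} and {\rm(N2)}. Let $\lambda=1$ and $\psi_0\in H^1(\R^2)$ with $\|\psi_0\|_2\le\|Q\|_2$. Then $T^*=\infty$ almost surely.
\end{theorem}

\begin{proof}
It remains to treat $M=M_Q$. Suppose that $\PP[T^*<\infty]>0$. For $k\ge2$, let $B$ be the event on which $T^*<\infty$ and both limits in \eqref{clock} lie in $(1/k,k)$. By Lemma \ref{rate} we may fix $k$ with $\PP[B]>0$.

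The stopping times $\sigma_n=n\wedge\inf\{t:\|\psi(t)\|_{H^1}\ge n\}<T^*$ increase to $T^*$, and $B\in\bigvee_n\cF_{\sigma_n}$. Put $\alpha_n=V(\sigma_n)^{5/2}>0$ and
\[
B_n=B\cap\{\alpha_n/k<\Lambda(T^*)-\Lambda(\sigma_n)<k\alpha_n\}.
\]
Then $1_{B_n}\to1_B$, so $\PP[B_n|\cF_{\sigma_n}]\to1_B$ in $L^1$ by L\'evy's theorem. Given $\delta\in(0,1/2)$, we can therefore choose $n$ such that $\PP[B_n|\cF_{\sigma_n}]\ge1-\delta$ on a set of positive probability. We argue on this set and write $\EE_n$ for the conditional expectation.

Let $\sigma=T^*\wedge\inf\{t:\Lambda(t)-\Lambda(\sigma_n)=k\alpha_n\}$. By \eqref{dD}, the drift of $\cD^2$ is at most $6\cD\,d\Lambda$. Localization and Doob's inequality give
\[
\EE_n\cD(\sigma)^2\le\cD(\sigma_n)^2+12k\alpha_n\big(\EE_n\cD(\sigma)^2\big)^{1/2}.
\]
The stopped process is thus an $L^2$-bounded submartingale, and $(\EE_n\cD(\sigma)^2)^{1/2}\le\cD(\sigma_n)+12k\alpha_n$. On $B_n$ we have $\sigma=T^*$ and $\cD(\sigma)=0$. Hence
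\[
\cD(\sigma_n)+\frac{\alpha_n}{2k}\le\cD(\sigma_n)+\EE_n[\Lambda(\sigma)-\Lambda(\sigma_n)]=\EE_n\cD(\sigma)\le\delta^{1/2}\big(\cD(\sigma_n)+12k\alpha_n\big).
\]
This is false when $\delta^{1/2}<1/(24k^2)$.
\end{proof}

\begin{remark}
Some condition like (N2) is necessary. A noise that is constant in space only changes the phase of \eqref{pc}. More generally, the coefficients $1$, $x_1$, $x_2$ and $|x|^2$ generate symmetries of the deterministic equation, and they satisfy $\Pi\xi_\ell=0$.
\end{remark}

\section{Decay for the linear equation}\label{s4}

From now on we assume (N3). For $X=(r,\zeta)\in\R^2\times\R^2$, consider the ambiguity function
\[
\sA_u(X)=\int u(x+r/2)\bar u(x-r/2)e^{-i\zeta\cdot x}dx .
\]
It satisfies $\sA_{S(t)u}(r,\zeta)=\sA_u(r-2t\zeta,\zeta)$, and $\int|\sA_u(r,\zeta)|^2d\zeta\le4\pi^2\|u\|_4^4$ with equality at $r=0$. The inverse Fourier transform of $|\sA_u|^2$ in $\zeta$ is
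\[
(r,r')\mapsto\int u(x)u(x+r+r')\bar u(x+r)\bar u(x+r')\,dx .
\]
Its symmetry in $r,r'$ gives the classical identity
\begin{equation}\label{unc}
\int|\sA_u|^2e^{-|X|^2/\delta^2}dX=\frac{\delta^4}4\int|\sA_u|^2e^{-\delta^2|X|^2/4}dX .
\end{equation}

Let $\|g\|_2=1$, $u=U(\cdot,0)g$ and $p(t,X)=\EE|\sA_{u(t)}(X)|^2$. Then $0\le p\le1$ and $\int p\,dX=4\pi^2$. Along the lines $\dot r=2\zeta$, It\^o's formula shows that $\sA_u$ has drift $(R(r)-R(0))\sA_u$. Its covariation with $\bar\sA_u$ has density $2\int(1-\cos k\cdot r)|\sA_u(r,\zeta+k)|^2\hat R\,dk$. So, along these lines,
\begin{equation}\label{kin}
\partial_tp+2\zeta\cdot\nabla_rp=\cJ p,\qquad\cJ h=2\int(1-\cos k\cdot r)\big(h(r,\zeta+k)-h(r,\zeta)\big)\hat R(k)\,dk .
\end{equation}
This is the fourth moment equation of \cite{GS}, in mixed variables. The jump rates are bounded, nonnegative and even in $k$. Hence $p/4\pi^2$ is the density of the Markov process with generator $\cL=2\zeta\cdot\nabla_r+\cJ$. We denote its semigroup by $P_t$.

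\begin{lemma}\label{corr}
Let $0\le h\in C_b^1$ vanish at $X=0$ and for large $|r|$. For every $\eps>0$ there is $0\le\chi\in C_b^1$ with $\cL\chi$ bounded and $\cL\chi\le\eps-h$.
\end{lemma}

\begin{proof}
The function $\chi=\int_0^T(1-s/T)P_sh\,ds$ satisfies $\cL\chi=-h+T^{-1}\int_0^TP_sh\,ds$. It suffices to show that $\int h\,d\pi_n\to0$, where $\pi_n$ are the normalized mean occupation measures over times $T_n\to\infty$, with arbitrary starting points.

Take $0\le\varpi\in C_c^\infty(\R^2)$ with $h\le\varpi(r)$. Let $\theta_N(\zeta)$ be a cutoff that equals $0$ for $|\zeta|\le N$ and $1$ for $|\zeta|\ge2N$. The function $h_N=\theta_N\int_0^\infty\varpi(r+2s\zeta)\,ds$ is $O(1/N)$, and $\cL h_N\le-\theta_N\varpi+C/N$. Hence $\int\theta_Nh\,d\pi_n\ls1/N$. It remains to show that every vague limit $\pi_\infty$ is concentrated at $X=0$.

We have $\int\cL\phi\,d\pi_\infty=0$ for $\phi\in C_c^1$. Removing cutoffs, first in $r$ and then in $\zeta$, gives $\int\cJ e^{i\alpha\zeta_1}d\pi_\infty=0$. Divide by $\alpha^2$ and let $\alpha\to0$. Then $\iint(1-\cos k\cdot r)k_1^2\hat R\,dk\,d\pi_\infty=0$, so $r=0$ almost everywhere. Testing with $\phi=(r\cdot\zeta)\phi_1$, $\phi_1\in C_c^1$, now shows that $\zeta=0$ almost everywhere.
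\end{proof}

Fix $1<\gamma<3$ and $\alpha\in(\gamma/3,1)$. Define $D>0$ by $\nabla^2R(0)=-D\,\mathrm{Id}$. The Kummer function
\[
\Theta(y)=\int_0^1s^{\alpha-1}(1-s)^{-\alpha}e^{-3s|y|^2/(16D)}ds
\]
satisfies $4D\Delta\Theta+\frac32y\cdot\nabla\Theta=-3\alpha\Theta$, $\Theta\asymp\la y\ra^{-2\alpha}$, and $|\nabla^n\Theta|\ls\Theta$ for $n\le3$.

\begin{lemma}\label{spread}
For $s,\tau\ge0$,
\[
\int p(s,X)\,\Theta\big(\la\tau\ra^{-3/2}(r+2\tau\zeta)\big)\,dX\ls\la\tau\ra^\gamma\la s+\tau\ra^{-\gamma}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: A supersolution.} Fix $t\ge0$ and $\tau_0\ge1$. For $0\le s\le t$, put $\tau=t-s$, $\vartheta=\tau_0+\tau$ and
\[
h_0(s,X)=\vartheta^{-\gamma}\Theta\big(\vartheta^{-3/2}(r+2\tau\zeta)\big).
\]
The quantity $r+2\tau\zeta$ is constant between jumps, and $\int(1-\cos k\cdot r)k\otimes k\,\hat R\,dk=D\,\mathrm{Id}+\nabla^2R(r)$. Let $4\eps=3\alpha-\gamma$. Taylor's formula gives $|(\partial_s+\cL)h_0|\ls h_0/\vartheta$ and
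\[
(\partial_s+\cL)h_0\le\vartheta^{-1}h_0\big(-4\eps+C_1|\nabla^2R(r)|+C_1\tau_0\vartheta^{-1}+C_1\vartheta^{-1/2}\big).
\]
Choose $0\le\varpi\in C_c^\infty$ with $C_1|\nabla^2R|\le\eps+\varpi$. For $\delta>0$, let $\chi$ be given by Lemma \ref{corr} for $h=\varpi(r)(1-e^{-|X|^2/\delta^2})$. Put $h_1=(1+\chi/\vartheta)h_0$. A jump by $k$ changes $h_0$ by $O(\vartheta^{-1/2}\la k\ra^3h_0)$. So, if $\tau_0$ is large depending on $\delta$, then $h_0\le h_1\le2h_0$ and
\[
(\partial_s+\cL)h_1\le C_1\tau_0\vartheta^{-2}h_1+C\vartheta^{-1-\gamma}e^{-|X|^2/\delta^2}.
\]
Let $n(s)=\int p(s)e^{-|X|^2/\delta^2}dX$. Since $\int\tau_0\vartheta^{-2}d\tau\le1$, Dynkin's formula and Gronwall's lemma give
\begin{equation}\label{ren}
\int p(s)h_0(s)\,dX\le C(\tau_0+t)^{-\gamma}+C\int_0^s(\tau_0+t-s')^{-1-\gamma}n(s')\,ds',
\end{equation}
with $C$ independent of $\delta$ and $\tau_0$.

\emph{Step 2: The source term.} We also require $\tau_0^{3/2}\ge1/\delta$. Then \eqref{unc} gives $n(t)\le C\delta^4\tau_0^\gamma\int p(t)h_0(t)\,dX$. Moreover,
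\[
\int_0^t(\tau_0+t-s)^{-1-\gamma}(\tau_0+s)^{-\gamma}ds\le C\tau_0^{-\gamma}(\tau_0+t)^{-\gamma}.
\]
By \eqref{ren}, the number $n_*=\sup_{t\le T}(\tau_0+t)^\gamma n(t)$ satisfies $n_*\le C\delta^4(\tau_0^\gamma+n_*)$. Fix $\delta$ small and then $\tau_0$. We obtain $n(t)\ls\la t\ra^{-\gamma}$, and \eqref{ren} yields the assertion.
\end{proof}

\begin{lemma}\label{decay}
For $\gamma<3$, $g\in L^2$ and $t\ge0$,
\[
\EE\|U(t,0)g\|_4^4\ls e^{-ct}\|S(t)g\|_4^4+\la t\ra^{-\gamma}\|g\|_2^4 .
\]
In particular, $\EE\int_n^{n+1}\|U(t,0)g\|_4^4\,dt\ls\la n\ra^{-\gamma}\|g\|_2^4$.
\end{lemma}

\begin{proof}
Let $\|g\|_2=1$ and $\gamma>1$. Put
\[
J(s)=\int p(s,-2(t-s)\zeta,\zeta)\,d\zeta=4\pi^2\EE\|S(t-s)u(s)\|_4^4 .
\]
The integral of $p(s)$ over any translate of this plane is at most $J(s)$. Iterating Duhamel's formula for \eqref{kin}, and dropping the loss term, we get $J(t)\le e^{4R(0)(t-s)}J(s)$. This settles $t\le2$. For $t>2$ it reduces the claim to a bound for $J(t-1)$.

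The loss rate in \eqref{kin} is $2(R(0)-R(r))\gtrsim\min(1,|r|^2)$. Put $\omega_\tau(\zeta)=\exp(-c\tau\min(1,\tau^2|\zeta|^2))$ and $r=-2\tau\zeta$. Duhamel's formula with the loss term gives
\[
J(t-1)\ls\int\omega_t\,p(0,-2t\zeta,\zeta)\,d\zeta+\int_1^t\!\!\iint\omega_\tau(1-\cos k\cdot r)\,p(t-\tau,r,\zeta+k)\hat R\,dk\,d\zeta\,d\tau .
\]
Splitting at $|\zeta|=1/t$, the first term is $\ls e^{-ct}J(0)+t^{-3}$. In the second term,
\[
\omega_\tau(1-\cos k\cdot r)\ls\la k\ra^2\big(e^{-c\tau}+\tau^{-1}1_{|r|\le2}\big),\qquad\la k\ra^2\hat R(k)\ls\Theta(2\tau\la\tau\ra^{-3/2}k).
\]
Change variables to $r$ and $\zeta'=\zeta+k$. This produces a factor $(2\tau)^{-2}$, and $2\tau k=r+2\tau\zeta'$. Lemma \ref{spread} bounds the result by
\[
C\int_1^t\big(e^{-c\tau}\tau^\gamma t^{-\gamma}+\tau^{-3}\la t-\tau\ra^{-\gamma}\big)d\tau\ls t^{-\gamma}.
\]
The last assertion follows from the Strichartz estimate.
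\end{proof}

We turn this into a criterion for scattering. Fix $\beta\in[0,2)$ and $\gamma\in(\max(2,1+\beta),3)$. Let $I_n=[n,n+1]$ and
\[
\|u\|_{\mathcal X}^3=\sum_{n\ge0}\la n\ra^{\beta/4}\|u\|_{L^4(I_n\times\R^2)}^3,\quad\Phi(g)=\EE\|U(\cdot,0)g\|_{\mathcal X},\quad\cS=\{T^*=\infty,\ \|\psi\|_{\mathcal X}<\infty\}.
\]
Since $3\gamma-\beta>4$, Lemma \ref{decay} and the Markov property show that the seminorm $\Phi$ satisfies
\begin{equation}\label{Phi}
\Phi(g)\ls\|g\|_2,\qquad\lim_{L\to\infty}\sup_{\|g\|_2\le1}\EE\Phi(U(L,0)g)=0 .
\end{equation}

\begin{lemma}\label{small}
There is $\eps_0>0$ such that the following hold.
\begin{itemize}
\item[\rm(i)] If $\Phi(\psi_0)\le\eps_0$, then $\PP[\cS]\ge1/2$.
\item[\rm(ii)] Almost surely on $\cS$, \eqref{r2} holds for the given $\beta$.
\item[\rm(iii)] There are $L\in\mathbb N$ and $\delta_1>0$, depending on $\psi_0$ only through $M$, with
\[
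\PP\Big[T^*>L,\ \int_0^L\|\psi\|_4^4\,dt<\delta_1,\ \Phi(\psi(L))>\eps_0\Big]\le\tfrac14 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $k>0$, let $\sigma=T^*\wedge\inf\{t:\|1_{[0,t]}\psi\|_{\mathcal X}=k\}$. Put $Z=\|1_{[0,\sigma)}\psi\|_{\mathcal X}\le k$ and $\alpha_n=\|1_{[0,\sigma)}\psi\|_{L^4(I_n\times\R^2)}$. Let $u_n$ solve the linear stochastic equation with zero datum and additional drift $i\lambda1_{I_n\cap[0,\sigma)}|\psi|^2\psi$. Then $\psi=U(\cdot,0)\psi_0+\sum_nu_n$ on $[0,\sigma)$.

The Strichartz estimates bound the second moment of the $Y$-norm of $u_n$ on $I_n$ by that of the $L^{4/3}$-norm of the forcing. The same holds up to any stopping time. Lenglart's inequality \cite[Proposition IV.4.7]{RY} therefore gives $\EE\|u_n\|_{Y(I_n)}\ls\EE\alpha_n^3$. After time $n+1$, $u_n$ follows the linear flow. Applying Lemma \ref{decay} conditionally on $\cF_{n+1}$, we find
\begin{equation}\label{un}
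\EE\Big[\sup_t\|u_n\|_2+\|u_n\|_{\mathcal X}+\|\la t\ra^{\beta/4}u_n\|_{L^4_{t,x}}\Big]\ls\la n\ra^{\beta/4}\EE\alpha_n^3 .
\end{equation}
The right sides sum to $\EE Z^3$. Hence $\EE Z\le\Phi(\psi_0)+Ck^2\EE Z$. For small $k$ this gives $\PP[Z=k]\le2\Phi(\psi_0)/k$. By \eqref{crit}, $\{Z<k\}\subset\cS$, which proves (i).

For (ii), sum \eqref{un} with arbitrary $k$. On $\{\sigma=\infty\}$ we have $\psi(t)-U(t,n)\psi(n)=\sum_{n'\ge n}u_{n'}(t)$, and these events exhaust $\cS$ as $k\to\infty$.

For (iii), let $u=U(\cdot,0)\psi_0$. On the event in question, \eqref{ws} and \eqref{Phi} give
\[
\eps_0<\Phi(u(L))+C\delta_1^{3/8}\|u\|_{L^4_{t,x}}^{1/2}.
\]
Choose $L$ large and $\delta_1$ small, and apply Markov's inequality.
\end{proof}

\section{Interaction estimates up to the critical mass}\label{s5}

We first construct a weight. Let $\theta$ be smooth and nondecreasing, with $\theta=1$ on $[0,1]$ and $\theta(r)=r$ for $r\ge2$. For small $\eps>0$ put
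\[
\eta(r)=\theta(r)^{-\eps}\theta(\eps^{1/\eps}r)^{-3}.
\]
Let $a$ be the radial function with $a''=\eta$ and $a(0)=a'(0)=0$, and let $a_s=s^2a(\cdot/s)$. Then $a=|z|^2/2$ for $|z|\le1$, and the derivatives of $a$ of orders one to four are bounded. The eigenvalues of $\nabla^2a$ are $\eta$ and $a'/r$, and
\begin{equation}\label{eta}
|\eta'|\le C_0\eps\eta,\qquad0\le a'/r-\eta\le C_0\eps1_{r>1}.
\end{equation}
Here and below, $c_0$ and $C_0$ are independent of $\eps$. For $r\le\eps^{-1/\eps}$, the second bound follows from $r|\eta'|\le C_0\eps$. For larger $r$ it holds because $a'/r$ decreases and $\eta(\eps^{-1/\eps})=\eps$.

\begin{lemma}\label{mor}
If $\eps$ is small enough, depending on $M$, then for all $s\ge1$ and all $0\le f\in H^1$ of mass $M$:
\begin{itemize}
\item[\rm(i)] $N_{a_s}(f)\ge c\|f\|_4^4-Cs^{-2}$, if $\lambda=-1$ or $M<M_Q$;
\item[\rm(ii)] $N_{a_s}(f)\ge c\,\Gamma(f)-Cs^{-2}m(f)$, if $\lambda=1$ and $M=M_Q$.
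\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: Local inequalities.} Replacing $f$ by $sf(s\,\cdot)$, we may assume $s=1$. Write $\eta_y(x)=\eta(|x-y|)$. The Gagliardo--Nirenberg inequality on unit squares gives
\begin{equation}\label{sq}
\iint\eta_y(x)|\nabla g(x)|^2g(y)^2\,dx\,dy\ge c_0\|g\|_4^4-C_0\|g\|_2^4 .
\end{equation}
This proves (i) for $\lambda=-1$. Let now $\lambda=1$. If $g$ has mass at most $M'$ in every ball of radius $1/8$, then
\begin{equation}\label{loc}
\int\eta_yg^4\le(2+C_0\eps)\frac{M'}{M_Q}\int\eta_y|\nabla g|^2+CM'\|g\|_2^2 .
\end{equation}
To see this, take a cutoff $0\le\chi\le1$ supported in $|x|<1/8$ with $\int\chi^2\le(1+\eps)\int\chi^4$. Apply \eqref{GN} to $\chi(\cdot-x_0)g$, and use $\int|\nabla(\chi g)|^2=\int(\chi^2|\nabla g|^2-g^2\chi\Delta\chi)$. Then multiply by $\eta_y(x_0)$ and integrate in $x_0$.

Put $B_y(g)=\int\eta_y(2|\nabla g|^2-g^4)$. By \eqref{eta}, and since $\Delta^2a=0$ for $|z|\le1$,
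\begin{equation}\label{NB}
N_a(f)\ge\int B_y(f)f(y)^2dy-C_0\eps\iint_{|z|>1}f(x)^4f(y)^2-Cm .
\end{equation}

\emph{Step 2: Small local mass.} Suppose that $f$ has mass at most $M_Q-\delta_0$ in every ball of radius $1/8$. For $\eps$ small depending on $\delta_0>0$, \eqref{loc} gives $B_y(f)\ge(\delta_0/M_Q)\int\eta_y|\nabla f|^2-C$. Then \eqref{sq} and \eqref{NB} yield $N_a(f)\ge c\|f\|_4^4-C$. This proves (i), with $\delta_0=M_Q-M$. If $M=M_Q$, our assumption implies $m\gtrsim\delta_0$, and (ii) follows in this case.

\emph{Step 3: Concentrated mass.} Let $M=M_Q$, and let $\delta_0$ be a small absolute constant. After a translation, the remaining case is that the mass of $f$ outside $|x|\le1/8$ is less than $\delta_0$. The mass outside $|x|\le1/4$ is then $O(m)$.

Choose smooth $\chi_0,\chi_1\ge0$ with $\chi_0^2+\chi_1^2=1$, $\chi_0=1$ for $|x|\le1/4$ and $\chi_0=0$ for $|x|\ge1/2$. Put $f_i=\chi_if$. Then
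\[
|\nabla f|^2=\sum_i\big(|\nabla f_i|^2-|\nabla\chi_i|^2f^2\big),\qquad f^4=f_0^4+f_1^4+2f_0^2f_1^2 .
\]
As in \cite{OT}, we apply the embedding $\dot W^{1,1}\subset L^2$ to $\chi_0\chi_1f^2$ and find
\[
\int f_0^2f_1^2\le C_0\delta_0\int_{|x|\le1/2}|\nabla f_1|^2+Cm .
\]
Combine this with \eqref{loc} for $f_1$, whose mass is at most $\min(\delta_0,Cm)$. For $\delta_0$ small,
\[
B_y(f)\ge B_y(f_0)+\int\eta_y|\nabla f_1|^2-Cm .
\]
For $|y|\le1/2$ we have $B_y(f_0)=2\cE(f_0)$. For other $y$, \eqref{eta} and $\cE(f_0)\ge0$ give $B_y(f_0)\ge-C_0\eps\|f_0\|_4^4$. The double integral in \eqref{NB} is at most $2\|f_0\|_4^4\|f_1\|_2^2+2M_Q\|f_1\|_4^4$. Using \eqref{sq} for $f_1$, we arrive at
\[
N_a(f)\ge M_Q\cE(f_0)+(c_0-C_0\eps)\|f_1\|_4^4-C_0\eps\|f_0\|_4^4\|f_1\|_2^2-Cm .
\]
Since $\|f_0\|_2^2=M_Q-\|f_1\|_2^2$, \eqref{GN} gives $\|f_0\|_4^4\|f_1\|_2^2\le2M_Q\cE(f_0)$. For small $\eps$, therefore,
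\[
N_a(f)\ge c\big(\cE(f_0)+\|f_1\|_4^4\big)-Cm .
\]
Finally, $0\le f-f_0\le f_1$ implies $\Gamma(f)\ls\Gamma(f_0)+\|f_1\|_4^4+\|f_0\|_4^4\|f_1\|_2^2$. By \eqref{GN}, this is $\ls\cE(f_0)+\|f_1\|_4^4$.
\end{proof}

For the rest of this section let $\lambda=1$, $M=M_Q$ and $V(0)<\infty$, and fix $\eps$ as in Lemma \ref{mor}. The solution is global by Theorem \ref{thm1}. The noise supplies energy at the rate $\mu\asymp m$, which is small when the solution is concentrated. We therefore measure time by
\[
A(t)=\int_0^tm\,ds .
\]

\begin{lemma}\label{Ainf}
$A(\infty)=\infty$ almost surely.
\end{lemma}

\begin{proof}
\emph{Step 1: If $A(\infty)<\infty$, then $m\to0$ and $E\to0$.} We work on this event. By \eqref{dE} and $E\ge0$, $E$ converges to a finite limit $E_\infty$. By \eqref{speed}, $m^{1/2}$ and $V^{1/2}$ are Lipschitz in time. Hence $m\to0$ and $V=O(t^2)$. The martingale part of $G$ has quadratic variation density $O(Vm)$, so it is $o(t)$ by Kronecker's lemma. Thus $G/t\to2E_\infty$ and $V/t^2\to4E_\infty$.

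For $n,t\ge1$, put $\tilde z=z/t$ and
\[
Z_n(t)=\frac d{dt}\int t\,a_n(\tilde z)\,d\nu=\int\big(a_n(\tilde z)+\nabla a_n(\tilde z)\cdot(2w-\tilde z)\big)\,d\nu .
\]
Apply Lemma \ref{ident} to the time-dependent weight $t^{-1}a_{nt}$. By Lemma \ref{mor}, the drift of $Z_n$ is
\[
\frac1t\int\nabla^2a_n(\tilde z)[2w-\tilde z,2w-\tilde z]\,d\nu+\frac4tN_{a_{nt}}(f)\ge-Cm .
\]
Its quadratic variation density is at most $4\mu V/t^2$. Both bounds are uniform in $n$. For fixed $n$ we have $Z_n(t)\to0$, since
\[
|Z_n|\ls n\big(t^{-1}+t^{-1}(mV)^{1/2}+(mE)^{1/2}\big).
\]

Let $\sigma=\inf\{t\ge1:A+E+V/t^2\ge k\}$ and $\alpha_T=\EE[A(\sigma)-A(\sigma\wedge T)]$, so that $\alpha_T\to0$. Integrating from $T$ to $\infty$ gives
\[
\EE\big[1_{\sigma=\infty}Z_n(T)\big]\ls\alpha_T+(k\alpha_T)^{1/2}.
\]
As $n\to\infty$, $Z_n(T)\to2G/T-V/(2T^2)$. As $T\to\infty$, this tends to $2E_\infty$. By bounded convergence, $E_\infty=0$ on $\{\sigma=\infty\}$. These events exhaust $\{A(\infty)<\infty\}$ as $k\to\infty$.

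\emph{Step 2: No direction carries more than half of the noise.} Define $T_f:\mathcal K\to L^2(\R^4;\R^2)$ by $T_fh=(\nabla h(x)-\nabla h(y))f(x)f(y)$. Then $\|T_f\|_{\rm HS}^2=\mu$. We claim that
\begin{equation}\label{half}
2\|T_q\|^2\le\|T_q\|_{\rm HS}^2\qquad(q\in\cQ).
\end{equation}
Euclidean motions act orthogonally on $\mathcal K$. We may thus center $q$, and then $T_q^*T_q$ commutes with rotations. If its top eigenvalue is multiple, the claim follows. Otherwise the top eigenfunction is radial, and $\|T_q\|^2$ is at most the trace over the radial subspace. That subspace has the kernel $\int J_0(|k||x|)J_0(|k||y|)\hat R\,dk$, where $J_n$ are the Bessel functions. Therefore
\begin{align*}
\|T_q\|^2&\le2M\iint|k|^2J_1(|k||x|)^2q(x)^2\hat R\,dx\,dk,\\
\|T_q\|_{\rm HS}^2&=2\int|k|^2\Big(M^2-\Big(\int J_0(|k||x|)q^2dx\Big)^2\Big)\hat R\,dk .
\end{align*}
The Cauchy--Schwarz inequality and $J_0^2+2J_1^2\le1$ prove \eqref{half}.

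\emph{Step 3: $E$ cannot tend to zero.} Suppose that $E$ and $m$ are below a small constant. By \eqref{GN} and \eqref{mf}, there is $q\in\cQ$ with $\|f-q\|_2^2\ls Em$. Moreover $\|T_f-T_q\|_{\rm HS}\ls\|f-q\|_2$ and $\mu\asymp m$. So \eqref{dE} and \eqref{half} give
\[
\frac{d\la E\ra}{dt}\le4E\|T_f\|^2\le2E\mu\,(1+C_1\sqrt E).
\]
For small $E>0$, the drift of $\log E$ is then at least $-C_1\mu/\sqrt E$, and that of $\sqrt E$ is at least $\mu/(8\sqrt E)$. Thus $\log E+8C_1\sqrt E$ is a local submartingale as long as $E$ and $m$ stay small. It is bounded above, so it almost surely does not tend to $-\infty$.

We apply this from each rational time at which $E>0$. Such times are dense, because the drift $\mu$ of $E$ is positive. It follows that $\{E\to0,\ m\to0\}$ is a null event. Step 1 completes the proof.
\end{proof}

Call a process $F\ge0$ \emph{negligible} if for every $\delta>0$ there is $C_\delta$ such that
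\[
\EE\int_0^\sigma F\,dt\le\delta\,\EE A(\sigma)+C_\delta\qquad\text{for all bounded stopping times }\sigma .
\]
Constants may now depend on $\psi_0$. Put $K=\int\eta(|z|)|w|^2d\nu$. Since $\nabla b$ is supported in $|z|\le1$,
\begin{equation}\label{mK}
|m'|\ls(mK)^{1/2}.
\end{equation}

\begin{lemma}\label{negl}
The processes $K$ and $m^2\|\psi\|_4^4$ are negligible.
\end{lemma}

\begin{proof}
\emph{Step 1: $K$ and $\Gamma(f)$.} By Lemma \ref{mor} and the monotonicity of $\eta$,
\[
\sd_{a_s}\ge c(K+\Gamma)-Cs^{-2}m\qquad(s\ge1).
\]
Also $|G_{a_s}|\ls sE^{1/2}$ and $\EE E(\sigma)\ls1+\EE A(\sigma)$. Hence \eqref{dG} gives
\[
\EE\int_0^\sigma\big(K+\Gamma+|\sd_{a_s}|\big)\,dt\ls s\big(1+\EE A(\sigma)\big)^{1/2}+s^{-2}\EE A(\sigma).
\]
Taking $s$ large shows that $K$ and $\Gamma$ are negligible.

\emph{Step 2: The forcing by the noise.} Let $\phi=2a_1-a_2$. Its radial derivative is $2\int_{r/2}^r\eta$. Thus $\phi=|z|^2/2$ near $0$ and $|\nabla\phi|^2\ls\eta b$, which gives $G_\phi^2\ls mK$. By Step 1, $\EE\int_0^\sigma|\sd_\phi|\,dt\ls1+\EE A(\sigma)$. The quadratic variation density of $G_\phi$ is
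\[
\kappa(f)^2=\sum_\ell\la\nabla\phi,\xi_\ell\ra_\nu^2\ls m^2 .
\]
Take $\chi\in C_c^\infty(\R)$ with $\chi''=1$ on $[-1,1]$. Apply It\^o's formula to the bounded process $\delta^2m\,\chi(G_\phi/(\delta m))$, with $0<\delta<1$. Its drift is at least
\[
\frac{\kappa^2}{2m}-Cm1_{|G_\phi|>\delta m}-C\delta|\sd_\phi|-C|m'|\ \ge\ \frac{\kappa^2}{2m}-C\delta\big(m+|\sd_\phi|\big)-C\delta^{-2}K ,
\]
where we used \eqref{mK}. It follows that $\kappa^2/m$ is negligible.

\emph{Step 3: Nondegeneracy near $\cQ$.} For $q\in\cQ$ we have $\kappa(q)^2=4\int|k\cdot\hat F|^2\hat R\,dk$, where $F=q^2(\nabla\phi*q^2)$ and $\hat F(k)=\int e^{-ik\cdot x}F\,dx$. The field $F$ is smooth, radial about the center of $q$, and decays exponentially. It is nonzero, since the Fourier transform of $q^2$ is analytic and $0\ne\nabla\phi\in L^2$. So $k\cdot\hat F$ is analytic and nonzero, and $\kappa(q)>0$.

As the width of $q$ tends to zero, Taylor's formula and $\sum_\ell(\Delta e_\ell)^2=\Delta^2R(0)>0$ show that $\liminf\kappa(q)/m(q)>0$. By continuity and translation invariance, for every $\delta>0$,
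\[
\kappa(q)\ge c_\delta\,m(q)\qquad\text{if }\|q\|_4^4\ge\delta/16 .
\]
Furthermore, $|\nabla\phi|(\sum_\ell|\xi_\ell|^2)^{1/2}\ls b$ implies
\[
|\kappa(f)-\kappa(q)|+|m(f)-m(q)|\ls\|f-q\|_2\big(m(f)^{1/2}+m(q)^{1/2}\big).
\]
Suppose that $\|f\|_4^4\ge\delta$ and that $\Gamma(f)/m$ is small, depending on $\delta$. Then there is $q\in\cQ$ with $\|q\|_4^4\ge\delta/16$ and $\|f-q\|_2^2/m$ small, so $\kappa(f)\ge c_\delta m/2$. In all cases, therefore,
\[
m1_{\|f\|_4^4\ge\delta}\le C_\delta(\Gamma+\kappa^2/m).
\]
By \eqref{mf}, $m^2\|f\|_4^4\ls\delta m+\Gamma+m1_{\|f\|_4^4\ge\delta}$. Since $\delta$ is arbitrary, the left side is negligible.
\end{proof}

\section{Almost sure scattering}\label{s6}

\begin{theorem}\label{thm2}
Assume {\rm(N3)}. Let $\psi_0\in H^1(\R^2)$, and suppose that one of the following holds:
\begin{itemize}
\item[\rm(a)] $\lambda=-1$;
\item[\rm(b)] $\lambda=1$ and $\|\psi_0\|_2<\|Q\|_2$;
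\item[\rm(c)] $\lambda=1$, $\|\psi_0\|_2=\|Q\|_2$ and $|x|\psi_0\in L^2$.
\end{itemize}
Then, almost surely, the solution of \eqref{nls} is global and
\[
\lim_{n\to\infty}\sup_{t\ge n}\|\psi(t)-U(t,n)\psi(n)\|_2=0,\qquad\int_0^\infty\la t\ra^\beta\|\psi(t)\|_4^4\,dt<\infty\quad\text{for all }\beta<2 .
\]
\end{theorem}

For a nonzero free wave with Schwartz datum, $\|S(t)g\|_4^4\asymp t^{-2}$ at large times, so the integral already diverges at $\beta=1$. The two exceptional solutions at the critical mass are covered by (c).

\begin{corollary}
Let $\lambda=1$, and let $\psi_0$ be the initial value of the soliton $e^{it}Q$ or of the collapsing solution \eqref{pc}. For every noise satisfying {\rm(N3)}, however weak, the solution is almost surely global and satisfies \eqref{r2}.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm2}]
Global existence was shown in Section \ref{s2} and Theorem \ref{thm1}. Fix $\beta\in[0,2)$. By Lemma \ref{small}(ii), we must prove $\PP[\cS]=1$.

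Each of the three classes of data is invariant under the flow, and $\cS$ is unchanged by integer shifts of time. It is therefore enough to prove $\PP[\cS]\ge1/4$ for all data in the class. Indeed, the Markov property then gives $\PP[\cS|\cF_n]\ge1/4$ for all $n$, and L\'evy's zero-one law applies.

Let $L$ and $\delta_1$ be as in Lemma \ref{small}(iii). Put $J_k=[kL,(k+1)L]$ and $B_k=\{\int_{J_k}\|\psi\|_4^4\,dt\ge\delta_1\}$. By the Markov property,
\begin{equation}\label{alt}
\PP\big[B_k\cup\{\Phi(\psi((k+1)L))\le\eps_0\}\,\big|\,\cF_{kL}\big]\ge\tfrac34 .
\end{equation}

\emph{Step 1: Cases} (a) \emph{and} (b). We have $|G_{a_s}|\ls sE^{1/2}$ and $\EE E(T)\ls T$ for $T\ge1$. By \eqref{dG} and Lemma \ref{mor}(i), with $s=T^{1/6}$,
\[
\EE\int_0^T\|\psi\|_4^4\,dt\ls sT^{1/2}+s^{-2}T\ls T^{2/3}.
\]
Hence $\PP[B_k]\le1/4$ for some $k$. By \eqref{alt} and Lemma \ref{small}(i), $\PP[\cS]\ge1/4$.

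\emph{Step 2: Case} (c). Put $m_k=m(kL)$ and $\Xi_k=\int_{J_k}(K+m^2\|\psi\|_4^4)\,dt$. By \eqref{mK}, $|m^{1/2}-m_k^{1/2}|\ls\Xi_k^{1/2}$ on $J_k$. In particular,
\begin{equation}\label{blk}
\int_{J_k}m\,dt\ls m_k+\Xi_k .
\end{equation}

We claim that $m_k\ls\Xi_k$ on $B_k$. To prove this, we may assume that $m_k/\Xi_k$ is large, so that $m_k/2\le m\le2m_k$ on $J_k$. If $m_k\le m_0/2$, then \eqref{mf} gives $m^2\|\psi\|_4^4\gtrsim m_k$ on $J_k$. Otherwise $\Xi_k\ge(m_0/4)^2\delta_1\gtrsim m_k$. This proves the claim.

Let $\sigma$ be the first positive multiple of $L$ at which $\Phi(\psi(\sigma))\le\eps_0$. On $\{kL<\sigma\}$, the claim and \eqref{alt} give
\[
m_k\ls\EE[\Xi_k|\cF_{kL}]+\PP[\sigma=(k+1)L\,|\,\cF_{kL}].
\]
Multiply by $1_{kL<\sigma}$, take expectations and sum over $k<n$. With \eqref{blk} we obtain
\[
\EE A(\sigma\wedge nL)\le C+C\,\EE\int_0^{\sigma\wedge nL}\big(K+m^2\|\psi\|_4^4\big)\,dt .
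\]
By Lemma \ref{negl}, the right side is at most $C'+\frac12\EE A(\sigma\wedge nL)$, with $C'$ independent of $n$. Hence $\EE A(\sigma)<\infty$. By Lemma \ref{Ainf}, $\sigma<\infty$ almost surely. Lemma \ref{small}(i), applied at time $\sigma$, now gives $\PP[\cS]\ge1/2$.
\end{proof}

\begin{remark}
In case (c), finite variance is used only in Step 1 of Lemma \ref{Ainf}. Data of critical mass and infinite variance give global solutions by Theorem \ref{thm1}, but we have not proved that these solutions scatter.
\end{remark}

\end{document}
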